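\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ve}{\varepsilon}
\newcommand{\db}{\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\title{Tangent cones of twisted K\"ahler-Einstein metrics and collapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

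\begin{abstract}
Ricci-flat metrics on a fibered Calabi-Yau manifold collapse to a twisted K\"ahler-Einstein metric on the base. We prove that this limit has a unique tangent cone at every point, with no assumption on the singularities of the base or of the discriminant. The cone is an affine variety, obtained by degenerating the base along a canonical valuation. This valuation and the volume density are computed by log canonical thresholds on the total space.
\end{abstract}

\maketitle

\section{Introduction}
Let $M^m$ be a projective manifold with a nowhere vanishing holomorphic $m$-form $\Omega$. Let $f:M\to N$ be a surjective morphism with connected fibers onto a normal projective variety of dimension $0<n<m$, and let $L$ be an ample line bundle on $N$. As $t\to\infty$, the Ricci-flat metrics in the classes $2\pi f^*c_1(L)+e^{-t}[\omega_M]$ collapse to a current $\omega\in 2\pi c_1(L)$ with bounded potentials \cite{ST,To}. Let $D$ be the union of the singular locus of $N$ and the critical values of $f$. On $N_0=N\backslash D$ the current $\omega$ is a smooth K\"ahler metric, and
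\begin{equation}\label{twisted}
\omega^n=c\,f_*(\Omega\wedge\overline{\Omega}),\qquad \Ric(\omega)=\omega_{\rm WP}\geq 0,
\end{equation}
where $\omega_{\rm WP}$ is the Weil-Petersson form of the fibers.

Gross-Tosatti-Zhang \cite{GTZ} single out the problem of describing the singularities of $\omega$ along $D$. For $n=1$ the answer was known (see e.g. \cite{He}). They show that $\omega$ is conical up to logarithmic factors wherever $N$ is smooth and $D$ has simple normal crossings. Here we describe $\omega$ at an arbitrary point.

\subsection{Tangent cones}
By work of Song-Tian-Zhang \cite{STZ} and Sz\'ekelyhidi \cite{Sz}, the Ricci-flat metrics converge in the Gromov-Hausdorff topology to the completion of $(N_0,\omega)$, and this completion is homeomorphic to $N$. We denote it by $(N,d)$. Its tangent cones are metric cones, which a priori depend on the sequence of scales. Our first main result is:

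\begin{theorem}\label{main1}
For every $y\in N$, the spaces $(N,d/r,y)$ converge in the pointed Gromov-Hausdorff topology, as $r\to0$, to a metric cone $(C,o)$. This cone is homeomorphic to an $n$-dimensional affine variety $V\subset\C^\nu$, with dilations acting by $z_i\mapsto\lambda^{a_i}z_i$, $a_i>0$. On a dense Zariski open subset of $V$ the metric is a smooth K\"ahler cone metric with nonnegative Ricci curvature.
\end{theorem}

For noncollapsed limits of polarized K\"ahler-Einstein manifolds this is a theorem of Donaldson-Sun \cite{DS2}, recently extended to conical K\"ahler-Einstein pairs by Karmakar \cite{Kar}. For polarized limits with only a lower Ricci bound, tangent cones are still affine varieties by Liu-Sz\'ekelyhidi \cite{LS}, but they need not be unique \cite{Kar}. In our case $\omega_{\rm WP}$ is unbounded, and it may concentrate or escape to the boundary of the moduli space when we blow up.

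\subsection{The volume density}
Let $(R,\fm)$ be the local ring of $N$ at $y$. Let $\Theta(y)$ be the volume density at $y$, normalized to equal $1$ at points of $N_0$. For an $\fm$-primary ideal $\fb$, let $\mult(\fb)$ be its multiplicity, and let $\lct(\fb)$ be the log canonical threshold of $\fb\cdot\mathcal{O}_M$ \emph{on the total space} $M$. For a real valuation $w$ of $\C(M)$ centered over $y$, let $A(w)$ be its log discrepancy on $M$ \cite{JM}, and put
$$\vol(w)=\lim_{a\to\infty}\frac{n!}{a^n}\dim R/\{g\in R:\ w(g)\geq a\}.$$

\begin{theorem}\label{main2}
Let $y\in N$.
\begin{itemize}
\item[(a)] We have
$$n^n\Theta(y)=\inf_{\fb}\lct(\fb)^n\mult(\fb)=\min_{A(w)<\infty}A(w)^n\vol(w).$$
\item[(b)] For every nonzero $g\in R$ the limit
$$v(g)=\lim_{r\to0}\frac{\log\sup_{B(y,r)}|g|}{\log r}$$
exists. Every minimizer $w$ with $A(w)=n$ restricts to $v$ on $R$.
\item[(c)] The graded ring $\gr_vR$ is finitely generated, and $V$ is a flat graded degeneration of $W=\Spec\gr_vR$. There are $g_1,\dots,g_\nu\in\fm$ such that
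$$\max_i|g_i(x)|^{1/v(g_i)}=d(y,x)^{1+o(1)}\quad\text{as }x\to y.$$
\end{itemize}
\end{theorem}

When $n=1$, part (a) is the known formula for the cone angle as the log canonical threshold of the fiber. In general the minimized quantity is a relative version of the normalized volume of C. Li \cite{Li}, in the form given by Y. Liu \cite{Liu}. For noncollapsed K\"ahler-Einstein limits, the analogous statements are due to Donaldson-Sun \cite{DS2}, Hein-Sun \cite{HeS} and Li-Xu \cite{LX}.

New phenomena appear already for elliptic threefolds. In section \ref{sectex} we find that at an ordinary cusp of the discriminant, the tangent cone is the product of $\C$ with a cone of angle $5\pi/3$. At all nearby points the density is $1$.

We do not prove that $V$ is normal or K-polystable, and we do not treat the K\"ahler-Ricci flow setting of \cite{GTZ}.

\subsection{Strategy of proof}
Sections \ref{sectpeak} and \ref{sectring} construct holomorphic functions on tangent cones. Gaussian peak sections go back to \cite{DS1}, and were used in this setting in \cite{Sz}. We need them at every small scale, and we obtain them from a Poincar\'e lemma for $1$-forms on almost conical balls.

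In \cite{DS2}, the degrees of the holomorphic functions on a tangent cone are rigid because they are algebraic numbers. This comes from the Einstein equation, and we argue differently. In section \ref{sectdens} we build a valuation with $A^n\vol\leq n^n\Theta$ from the decay rates of holomorphic functions on small balls. The opposite inequality follows from Berndtsson's convexity theorem \cite{Be}, applied to a ray of envelopes of the type introduced by Ross-Witt Nystr\"om \cite{RWN}. Equality forces the contact sets of these envelopes to be complements of metric balls, up to small measure, at all small scales. In section \ref{sectval} we deduce Theorem \ref{main2}. Up to this point no Hodge theory is used.

In section \ref{secthodge} we show that the volume form of a tangent cone is determined, up to finitely many choices, by a point of a projective variety. This uses the semiampleness of the Hodge bundle, proved by Bakker-Filipazzi-Mauri-Tsimerman \cite{BFMT}. In section \ref{sectuniq} we prove Theorem \ref{main1}, by the slice argument of \cite{DS2} together with a local uniqueness result for the cone metric.

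\section{Analysis on the base}\label{sectprel}
We enlarge $D$ to the zero set of a section $s_D$ of a power of $L$, so that $N_0$ is affine. We write $dd^c=\sqrt{-1}\partial\db$, $\Delta$ for the Riemannian Laplacian, and
$$\mu=(2\pi)^{-n}\omega^n,\qquad \Theta(x,r)=\frac{\mu(B(x,r))}{(r^2/2)^n}.$$
The bundle $L$ carries a metric with curvature $\omega$. Locally it is $e^{-\phi}$, with $\phi$ bounded and $\Delta\phi=2n$ on $N_0$.

\begin{theorem}[\cite{STZ,Sz}]\label{rcd}
The identity of $N_0$ extends to a homeomorphism from the completion of $(N_0,\omega)$ to $N$. With the Riemannian measure of $N_0$, the completion is a noncollapsed $\mathrm{RCD}(0,2n)$ space.
\end{theorem}

We use the following standard facts about such spaces and their blowup limits \cite{AH,AHT,DG,Ji}.
\begin{itemize}
\item[(R1)] $\Theta(x,r)\leq1$ is nonincreasing in $r$ and continuous under Gromov-Hausdorff convergence. It tends to $1$ as $r\to0$ for a.e. $x$. If $\Theta(o,\cdot)$ is constant, the space is a metric cone with vertex $o$.
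\item[(R2)] Subharmonic functions satisfy the mean value inequality. Functions with constant Laplacian satisfy interior gradient estimates. The heat kernel satisfies Gaussian bounds.
\item[(R3)] Along a convergent sequence of spaces, heat kernels converge, and sequences bounded in $W^{1,2}$ subconverge in $L^2_{\rm loc}$. Bounded functions with a given constant Laplacian subconverge locally uniformly and strongly in $W^{1,2}_{\rm loc}$. Conversely, every such function on a ball of the limit has \emph{lifts} on each smaller ball, with the same Laplacian, which converge to it.
\item[(R4)] On a cone put $\rho=d(o,\cdot)^2/2$. Then $\Delta\rho=2n$ and $\mu\{\rho<\lambda\}=\Theta(o)\lambda^n$. A harmonic function on a ball about $o$ is a locally uniformly convergent sum of homogeneous ones. The degrees are discrete with finite multiplicity, and different degrees are orthogonal for every radial weight.
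\end{itemize}

The function $\log|s_D|$ has constant Laplacian on $N_0$ and tends to $-\infty$ along $D$. The usual double logarithmic cutoff therefore gives functions $\chi\to1$, supported in $N_0$, with $\int|\nabla\chi|^2\to0$. So we may ignore $D$ when integrating by parts a bounded function against an $L^2$ vector field, and bounded subharmonic functions extend across $D$. In particular, holomorphic functions and the potentials $\phi$ are locally Lipschitz for $d$. The Bochner formula and Moser iteration then give, as in \cite{DS1},
\begin{equation}\label{moser}
\sup|s|+\sup|\nabla s|\leq C\|s\|_{L^2},\qquad s\in H^0(N,L^k),
\end{equation}
with norms taken with respect to $k\omega$, and $C$ independent of $k$.

Since $N_0$ is Stein and $\Ric(\omega)\geq0$, H\"ormander's estimate \cite{De} holds for $L^k$ on $(N_0,k\omega)$, with a uniform constant. A holomorphic function on an open subset of $N_0$ which is locally in $L^2(\mu)$ near $D$ extends across $D$. Indeed, by \eqref{twisted} its pullback to $M$ extends, and $f_*\mathcal{O}_M=\mathcal{O}_N$.

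We pass to subsequences without comment. Each argument involves only countably many sequences.

\section{Peak sections}\label{sectpeak}
In the next two lemmas, $k_j\to\infty$ and $N_j=(N,k_j\omega,x_j)$ converges to a cone $(C,o)$. We write $B_j(s)$ for the ball of radius $s$ about $x_j$, and $\mu_j=k_j^n\mu$. Let $\rho_j$ be lifts of $\rho$ and let $X_j=\nabla\rho_j$. We have $|X_j|^2-2\rho_j\to0$ in $L^1_{\rm loc}$, and
$$\Delta\left(\tfrac12|X_j|^2-\rho_j\right)\geq|\nabla X_j-\mathrm{Id}|^2.$$
Hence $\nabla X_j-\mathrm{Id}\to0$ in $L^2_{\rm loc}$, as in \cite{CC}. We call $1$-forms $\beta_j$, smooth on $B_j(1)\cap N_0$, \emph{tame} if $d^*\beta_j=0$ and $\sup|\beta_j|+\|\nabla\beta_j\|_{L^2}\leq C$.

\begin{lemma}\label{radial}
Let $\beta_j$ be tame, and let $u_j\to0$ in $L^2$ be bounded in $L^\infty\cap W^{1,2}$. Suppose that for some $a\geq0$,
$$\mathrm{Re}\langle du_j,\beta_j\rangle=\tfrac12X_j|\beta_j|^2+(1-a)|\beta_j|^2+o(1)\quad\text{in }L^1_{\rm loc}.$$
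Then the pushforwards of $|\beta_j|^2\mu_j$ by $\rho_j$ subconverge on $(0,\frac12)$ to $c\rho^{n-2+a}d\rho$, for some $c\geq0$. If $a=0$ then $c=0$.
\end{lemma}
\begin{proof}
Multiply by $\zeta(\rho_j)$, with $\zeta\in C^\infty_c(0,\frac12)$, and integrate both sides by parts. The left side tends to $0$. So the limit measure annihilates $(n-1+a)\zeta+\rho\zeta'$ for all $\zeta$, which gives the formula. Its density is at most $C\rho^{n-1}$, which gives the last claim.
\end{proof}

\begin{lemma}\label{poincare}
Let $\beta_j$ be real and tame, with $\|d\beta_j\|_{L^2}\to0$. Then, along a subsequence, there are harmonic functions $\theta_j$ with $\|\beta_j-d\theta_j\|_{L^2(B_j(1/2))}\to0$.
\end{lemma}
\begin{proof}
We identify $1$-forms and vector fields. For $u_j=\beta_j(X_j)$ we have, in $L^2_{\rm loc}$,
\begin{equation}\label{cartan}
\nabla u_j=\nabla_{X_j}\beta_j+\beta_j+o(1)=[X_j,\beta_j]+2\beta_j+o(1).
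\end{equation}
The fields $X_j$ and $\beta_j$ have constant divergence, so their bracket is divergence free. Therefore $u_j$ subconverges to a harmonic function $u$, and $|u|\leq C\,d(o,\cdot)$. Expand $u=\sum_{a>0}u_a$ and put $\theta=\sum u_a/a$, so that $\langle\nabla\rho,\nabla\theta\rangle=u$.

Let $\theta_j$ be harmonic lifts of $\theta$, and replace $\beta_j$ by $\beta_j-d\theta_j$. By the Bochner formula, the hypotheses still hold on a slightly smaller ball, and now $u_j\to0$. By \eqref{cartan}, Lemma \ref{radial} applies with $a=0$.
\end{proof}

Cover $N$ by finitely many open sets on which $L$ is trivial, with Lebesgue number $2r_0$. For each $x$ choose one that contains $B(x,2r_0)$, with potential $\phi$. For $r\leq r_0$ define
$$\mathcal{E}(x,r)=\inf_\theta\frac{1}{r^2\mu(B(x,r))}\int_{B(x,r)}|d^c\phi-d\theta|^2d\mu,$$
where $\theta\in W^{1,2}_{\rm loc}(B(x,r))$. Since $d^*d^c\phi=0$, the minimizer $\theta$ is harmonic. So $\alpha=d^c\phi-d\theta$ is locally bounded, $d^*\alpha=0$, and $d\alpha=\omega$ is parallel. Hence $\Delta|\alpha|^2\geq2|\nabla\alpha|^2$. After rescaling $r$ to $1$, we get on $B(x,1/2)$
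\begin{equation}\label{gauge}
\sup|\alpha|^2+\int|\nabla\alpha|^2\leq C\mathcal{E}(x,r).
\end{equation}

\begin{lemma}\label{energy}
$\mathcal{E}(x,r)\leq C$ for all $x\in N$ and $r\leq r_0$.
\end{lemma}
\begin{proof}
Say that $r$ is a $\delta$-conical scale at $x$ if $r\leq\delta r_0$ and $\Theta(x,\delta r)-\Theta(x,r/\delta)\leq\delta$. We claim that there is $\delta>0$ such that, at every $\delta$-conical scale with $\mathcal{E}(x,r)\geq1/\delta$, we have $\mathcal{E}(x,r/4)\leq\frac12\mathcal{E}(x,r)$.

Otherwise, after rescaling, we get a sequence converging to a cone, with $\mathcal{E}_j\to\infty$. By \eqref{gauge}, the forms $\beta_j=\mathcal{E}_j^{-1/2}\alpha_j$ are tame on $B_j(1/2)$, and $d\beta_j\to0$. Lemma \ref{poincare} gives a contradiction.

By (R1), the number of scales $4^{-l}r_0$ that are not $\delta$-conical is bounded independently of $x$. At every scale $\mathcal{E}(x,r/4)\leq C\mathcal{E}(x,r)$. Finally $\mathcal{E}(x,r_0)\leq C$, because $\phi$ is Lipschitz. The lemma follows.
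\end{proof}

\begin{proposition}\label{peak}
For every $\ve>0$ there is $\delta>0$ with the following property. If $k\in\mathbb{N}$ and $k^{-1/2}$ is a $\delta$-conical scale at $x$, then there is $\sigma\in H^0(N,L^k)$ such that $|\sigma|-e^{-kd(x,\cdot)^2/4}$ has norm at most $\ve$, both in $L^\infty$ and in $L^2(k^n\mu)$.
\end{proposition}
\begin{proof}
It suffices to treat a sequence $N_j$ converging to a cone. Fix $\Lambda$. By Lemma \ref{energy} and \eqref{gauge}, there are $\theta_j$ such that $\beta_j=d^c(k_j\phi-\rho_j)-d\theta_j$ is tame on $B_j(2\Lambda)$. Moreover $d\beta_j=k_j\omega-dd^c\rho_j\to0$ in $L^2$. By Lemma \ref{poincare} we may change $\theta_j$ so that $\beta_j\to0$ in $L^2(B_j(\Lambda))$.

Put $g_j=\frac12(k_j\phi-\rho_j)+\sqrt{-1}\theta_j$. Then $\db g_j\to0$ in $L^2(B_j(\Lambda))$. In the local frame, $e^{g_j}$ is a section of $L^{k_j}$ of norm $e^{-\rho_j/2}$. Cut it off between radii $\Lambda-1$ and $\Lambda$, and correct it to a holomorphic section by H\"ormander's estimate. The $L^2$ norm of the correction tends to $0$ as $j\to\infty$ and then $\Lambda\to\infty$. The $L^\infty$ statement follows from the $L^2$ statement and \eqref{moser}.
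\end{proof}

\section{Holomorphic functions on tangent cones}\label{sectring}
From now on we fix $y\in N$ and write $\Theta=\Theta(y)$. Given $r_j\to0$, let $k_j=\lfloor r_j^{-2}\rfloor$, and suppose that $N_j=(N,k_j\omega,y)$ converges to $(C,o)$. We write $\rho$ also for the function $k_jd(y,\cdot)^2/2$ on $N_j$. Proposition \ref{peak} gives $\sigma_j\in H^0(L^{k_j})$ with $|\sigma_j|^2-e^{-\rho}\to0$. For $\kappa\in\mathbb{N}$ let
$$\mathcal{H}_j^\kappa=\{s/\sigma_j^\kappa:\ s\in H^0(N,L^{\kappa k_j})\},$$
with the norm $\|s\|_{L^2(\mu_j)}$. For large $j$, its elements are holomorphic on any given ball $B_j(\Lambda)$. On $C$ put $\|F\|_\kappa^2=\int|F|^2e^{-\kappa\rho}d\mu$.

Let $R_C^a$ be the space of complex harmonic functions on $C$, homogeneous of degree $a$, whose harmonic lifts satisfy $\db F_j\to0$ in $L^2$ on every ball. This condition does not depend on the lifts. We pass to a subsequence along which all the norms $\|\db F_j\|$ on balls of integer radius converge, so that further subsequences give the same spaces. Let $R_C=\bigoplus_aR_C^a$ and $h_C(a)=\dim R_C^{\leq a}$.

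\begin{proposition}\label{ring}
\begin{itemize}
\item[(i)] For every $\kappa$, each $F\in R_C$ is a locally uniform limit of elements of $\mathcal{H}_j^\kappa$ whose norms tend to $\|F\|_\kappa$.
\item[(ii)] If holomorphic functions converge uniformly near $o$ to $F$, then all homogeneous components of $F$ lie in $R_C$.
\item[(iii)] $R_C$ is an integral domain, and it separates the points of $C$.
\item[(iv)] $h_C(a)\leq(1+o(1))\Theta a^n/n!$ as $a\to\infty$, uniformly over all tangent cones at $y$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Cut off $F_j\sigma_j^\kappa$ at radius $\Lambda$, apply H\"ormander's estimate, and let $j\to\infty$ and then $\Lambda\to\infty$.

(ii) Let $P$ be the lowest component of $F$, of degree $a$, which we may assume positive. Let $P_j$ be harmonic lifts of $P$ on a large ball, and put $\beta_j=\db P_j$ and $u_j=X_jP_j-aP_j$. Then $\beta_j$ is tame, $u_j\to0$, and
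$$\db u_j=\nabla_{X_j}\beta_j+(1-a)\beta_j+o(1).$$
By Lemma \ref{radial}, $\int_{\rho<s}|\db P_j|^2\to cs^{n-1+a}$. For small $s$ this limit is at most $\int_{\rho<s}|\nabla(F-P)|^2=o(s^{n-1+a})$, because $F$ is a limit of holomorphic functions. So $c=0$ and $P\in R_C$. By (i) we may subtract $P$ and repeat.

(iii) By (i) and (ii), $R_C$ is a ring. For $F\in R_C$ the functions $\log(|F|^2+\ve)$ are limits of subharmonic functions. If $P_t$ denotes the heat flow, it follows that
\begin{equation}\label{logsub}
\log|F|^2\leq P_t\log|F|^2.
\end{equation}
So a nonzero $F$ vanishes only on a null set, and $R_C$ is a domain.

Let $x\neq x'$ with $\rho(x)\geq\rho(x')$, and let $x_j\to x$. For large fixed $\kappa$, and then large $j$, Proposition \ref{peak} applies at $x_j$ with $k=\kappa k_j$ and a small $\ve$. Dividing this section by $\sigma_j^\kappa$ and passing to the limit gives $F$ with
$$|F(x)|\geq(1-\ve)e^{\kappa\rho(x)/2},\qquad |F(x')|\leq2\ve e^{\kappa\rho(x')/2}.$$
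Some homogeneous component of $F$ separates $x$ and $x'$.

(iv) Let $p$ be the heat kernel at $x$ at time $\frac12$, with respect to the Riemannian measure. Combine \eqref{logsub} with $P_t\rho=\rho+2nt$ and Jensen's inequality. This gives
$$|F|^2e^{-\rho}(x)\leq\frac{\gamma(x)}{n!}\|F\|_1^2,\qquad\gamma(x)=(2\pi)^n\exp\left(n+\int p\log p\right).$$
On $\R^{2n}$ we have $\gamma=1$. By (R2) and (R3), $\gamma\leq C$, and $\gamma(x)\leq1+\ve$ whenever $\Theta(x,1/\delta)\geq1-\delta$, with $\delta=\delta(\ve)$.

As $s\to0$, the integrals $\int_{B(o,1)}(1-\Theta(x,s))d\mu$ decrease to $0$. By Dini's theorem this is uniform on the compact set of tangent cones. After rescaling, we get $\int_{\rho<\lambda}\gamma\,d\mu\leq(1+o(1))\Theta\lambda^n$ as $\lambda\to\infty$.

Let $F_i$ be a homogeneous orthonormal basis of $R_C^{\leq a}$ for $\|\cdot\|_1$. Then $\sum|F_i|^2e^{-\rho}\leq\gamma/n!$. Under the measure $|F_i|^2e^{-\rho}\mu$, the function $\rho$ has the Gamma distribution with parameter $\deg F_i+n$. So each of these measures has mass $1-o(1)$ in $\{\rho<(1+\ve)a\}$. Integrating over this set proves (iv).
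\end{proof}

\section{The volume density}\label{sectdens}
We use the fact that $\lim n!\dim(R/\fc_l)/l^n=\lim\mult(\fc_l)/l^n$ for a graded sequence of $\fm$-primary ideals \cite{LM}. We call this number $\mult(\fc_\bullet)$. Let $U$ be an affine neighborhood of $y$. We write $|F|_r$ for the root mean square of $F$ on $B(y,r)$, or on $B(o,r)\subset C$.

\subsection{The upper bound}
\begin{proposition}\label{upper}
There is a graded sequence of $\fm$-primary ideals $\fc_l$ with $\lct(\fc_l)\leq n/l$ and $\mult(\fc_\bullet)\leq\Theta$. There is a valuation $w$ centered over $y$ with $A(w)\leq n$ and $\vol(w)\leq\Theta$.
\end{proposition}
\begin{proof}
Let $\mathcal{A}_j$ be the Hilbert space of $L^2$ holomorphic functions on $B(y,2^{-j})$, with norm $|\cdot|_{2^{-j}}$. Fix $j_0$ so that $B(y,2^{-j_0})\Subset U$. Let $S_p$ be the infimum, over all blowup sequences, of the sum of the $p$ lowest degrees of $R_C$, counted with multiplicity. By Proposition \ref{ring}(iv),
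\begin{equation}\label{sp}
S_p\geq(1-o(1))\frac{n}{n+1}\,p\left(\frac{n!\,p}{\Theta}\right)^{1/n}.
\end{equation}
On $R_C^a$ we have $|F|_{1/2}=2^{-a}|F|_1$. By compactness and Proposition \ref{ring}(ii), the $p$-th exterior power of the restriction $\mathcal{A}_j\to\mathcal{A}_{j+1}$ therefore has norm at most $2^{-S_p}+o(1)$.

Take all limits in $j$ along a fixed nonprincipal ultrafilter. Let $\varsigma_{1,j}\geq\varsigma_{2,j}\geq\cdots$ be the singular values of $\mathcal{A}_{j_0}\to\mathcal{A}_{j-1}$, and put $b_i=-\lim j^{-1}\log_2\varsigma_{i,j}$. Norms of exterior powers are submultiplicative, so
\begin{equation}\label{bi}
b_1+\dots+b_p\geq S_p.
\end{equation}

Consider sequences $g_j$ that are bounded in some finite-dimensional subspace of $\C[U]$ and satisfy
$$\sup_{B(y,2^{-j})}|g_j|\leq2^{-(l-o(1))j}.$$
Let $\fc_l$ be the set of their limits. These sets form a graded sequence of ideals. Holomorphic functions are Lipschitz, so $\fm^l\subset\fc_l\subset\fm$.

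Let $p=\#\{i:b_i<l\}$. Any $(p+1)$-dimensional subspace of $\C[U]$ contains a unit vector $g_j$ orthogonal to the first $p$ singular vectors. By the mean value inequality, $\lim g_j\in\fc_l$. Hence $\dim R/\fc_l\leq p$. If $e=\mult(\fc_\bullet)>0$, it follows that $b_i\leq(1+o(1))(n!\,i/e)^{1/n}$. Comparing with \eqref{sp} and \eqref{bi} gives $e\leq\Theta$.

Let $g^i=\lim g^i_j$ generate $\fc_l$, and let $c<\lct(\fc_l)$. By the semicontinuity theorem of Demailly-Koll\'ar \cite{DK}, the functions $(\sum_i|g^i_j\circ f|^2)^{-c}$ are bounded in $L^1$ on a fixed neighborhood of $f^{-1}(y)$, along a subsequence realizing these limits. By \eqref{twisted},
$$2^{2c(l-o(1))j}\mu(B(y,2^{-j}))\leq C.$$
Since $\mu(B(y,r))\geq C^{-1}r^{2n}$, we get $cl\leq n$.

By Jonsson-Musta\c{t}\u{a} \cite[Theorem A]{JM}, some valuation $w$ computes the log canonical threshold of $\fc_\bullet\cdot\mathcal{O}_M$. After scaling, $w(\fc_l)\geq l$ for all $l$, and $A(w)\leq n$. Then $\vol(w)\leq e$.
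\end{proof}

\subsection{The lower bound}
Let $w$ be any valuation centered over $y$ with $A=A(w)<\infty$. Put $\fa_a=\{g\in R:w(g)\geq a\}$, and define $\fa_{>a}$ similarly. These ideals have finite colength, so we may also apply them to analytic germs.

\begin{lemma}\label{convex}
For all large $k$ there is a bounded Borel function $H_k\geq0$ on $N$, with the following properties.
\begin{itemize}
\item[(i)] $\limsup_{k\to\infty}k^n\mu\{H_k<\lambda\}\leq\vol(w)\lambda^n$ for all $\lambda>0$.
\item[(ii)] Let $a\geq0$. If $s\in H^0(L^k)$ is $L^2$-orthogonal to all sections in $\fa_{>a}$, then
$$\int H_k|s|^2d\mu\leq(a+A)\int|s|^2d\mu.$$
\end{itemize}
\end{lemma}
\begin{proof}
Fix $l\in\mathbb{N}$, generators $g_i$ of $\fa_l$, and $G=\frac1l\log\sum|g_i|^2$. For $\lambda\in k^{-1}\mathbb{Z}\cap[0,\sqrt k]$, let $u_\lambda$ be the largest $k\omega$-psh function with $u_\lambda\leq0$ and $u_\lambda\leq\lambda G+O(1)$ near $y$. In particular $u_0=0$.

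Work on a log resolution of $\fa_l$, on which this ideal becomes $\mathcal{O}(-Z)$. For large $k$ the class $kL-\frac\lambda lZ$ is semiample. So $u_\lambda$ has the singularity type of $\lambda G$, and its nonpluripolar Monge-Amp\`ere mass is $k^nL^n-(\lambda/l)^n\mult(\fa_l)$. By \cite[Theorem 3.8]{DDL}, this Monge-Amp\`ere measure is at most $\mathbf{1}_{\{u_\lambda=0\}}k^n\mu$. Therefore
$$k^n\mu\{u_\lambda<0\}\leq(\lambda/l)^n\mult(\fa_l).$$
Put $H_k=\max\{\lambda:u_\lambda=0\}$. Letting $l\to\infty$ slowly with $k$ gives (i).

For (ii), fix $k$ and $l$, and put
$$U_t=\max_\lambda(u_\lambda+\lambda t),\qquad\|s'\|_t^2=\int|s'|^2e^{-U_t}d\mu.$$
Then $U_0=0$, each $U_t$ is bounded, and $U_t\geq tH_k$. The function $U_{\mathrm{Re}\,\tau}$ is $k\omega$-psh jointly in the point and in $\tau\in\C$. By \eqref{twisted}, $\|\cdot\|_t$ is the natural $L^2$ norm on $H^0(M,K_M+kf^*L)$.

Assume $\|s\|_0=1$, and let $\ell=\langle\cdot,s\rangle_0$. By Berndtsson's theorem (\cite{Be}; see \cite{HPS} for singular weights), the logarithm $\psi(t)$ of the squared dual norm of $\ell$ for $\|\cdot\|_t$ is convex. We have $\psi(0)=0$ and $\psi(t)\geq-\log\int|s|^2e^{-tH_k}d\mu$. So $\psi'(0^+)\geq\int H_k|s|^2d\mu$, and it remains to prove that
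\begin{equation}\label{slope}
\psi(t)\leq(a+A)t+C\quad\text{for }t\geq0.
\end{equation}

Let $w'$ be the monomial retraction of $w$ to a log resolution of $\fa_l\cdot\mathcal{O}_M$. By \cite{JM}, $w'\leq w$ on $R$, $w'(\fa_l)=w(\fa_l)\geq l$, and $A(w')\leq A$. Take coordinates $(z,z')$ at a general point of its center $\{z=0\}$. Let $w_i>0$ be the weight of $z_i$, and $A_i$ the log discrepancy of $\{z_i=0\}$. Then $A(w')=\sum w_iA_i$, and $\Omega\wedge\overline\Omega$ is comparable to $\prod|z_i|^{2A_i-2}$ times Lebesgue measure.

On the polydisc $\{|z_i|^2\leq ce^{-w_it},\ |z'|\leq c\}$ we have $G\leq-t+C$, and hence $U_t\leq C$. Expand $s'=\sum s'_\alpha(z')z^\alpha$ and integrate over this polydisc. By orthogonality of monomials,
$$\|s'\|_t^2\geq C^{-1}e^{-(a+A)t}\sum_{\sum\alpha_iw_i\leq a}\|s'_\alpha\|_{L^2}^2.$$
If the last sum vanishes then $s'\in\fa_{>a}$, so $\ell(s')=0$. By finite dimensionality, the sum is at least $C^{-1}|\ell(s')|^2$. This proves \eqref{slope}.
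\end{proof}

\begin{proposition}\label{lower}
$A(w)^n\vol(w)\geq n^n\Theta$. If equality holds and $A(w)=n$, then along every blowup sequence $H_{k_j}-\rho\to0$ in measure on each ball $B_j(\Lambda)$.
\end{proposition}
\begin{proof}
Let $S_j\in\mathcal{H}_j^1$ represent evaluation at $y$. By Proposition \ref{ring} and (R4), $S_j$ converges to the positive constant $S$ that represents evaluation at $o$. Also $\|S_j\|^2=S_j(y)\to\|S\|_1^2$.

Let $\varpi$ be a limit of the measures $(\rho,H_{k_j})_*\mu_j$ on $[0,\infty)\times[0,\infty]$, whose coordinates we call $(\rho,H)$. Lemma \ref{convex}, with $a=0$, gives
$$\int He^{-\rho}d\varpi\leq A\int e^{-\rho}d\varpi,\qquad\varpi\{H<\lambda\}\leq\varpi\{\rho<\gamma\lambda\},$$
where $\gamma=(\vol(w)/\Theta)^{1/n}$. The first inequality shows that $H$ is finite a.e., so $\gamma>0$. Since $e^{-\rho}$ is strictly decreasing, the second implies
$$\int_{H<\lambda}e^{-\rho}d\varpi\leq\int_{\rho<\gamma\lambda}e^{-\rho}d\varpi,$$
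with equality only if the two sets agree a.e. Pass to complements and integrate in $\lambda$. This gives
$$\int He^{-\rho}d\varpi\geq\frac1\gamma\int\rho e^{-\rho}d\varpi=\frac n\gamma\int e^{-\rho}d\varpi.$$
Thus $A\gamma\geq n$. If $A=n$ and $\gamma=1$, equality holds throughout, and $H=\rho$ a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(a)]
The formula with valuations follows from Propositions \ref{upper} and \ref{lower}. If a divisorial valuation $w$ computes $\lct(\fb)$, then $\mult(\fb)\geq w(\fb)^n\vol(w)$. Hence $\lct(\fb)^n\mult(\fb)\geq n^n\Theta$. The ideals $\fc_l$ show that this bound is sharp.
\end{proof}

\section{The metric valuation}\label{sectval}
Fix a minimizer $w$ with $A(w)=n$, and let $v=w|_R$. Put $h_v(a)=\dim R/\fa_{>a}$, so that $h_v(a)\sim\Theta a^n/n!$. We show that $v$ governs the geometry along every blowup sequence.

\subsection{Convergence of jets}
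\begin{lemma}\label{extend}
For each $a$ there is $\kappa_0$ with the following property. Let $\kappa\geq\kappa_0$ and $\ve>0$. For large $j$, every holomorphic function $F$ on $B_j(\ve)$ is congruent modulo $\fa_{>a}$ to an element of $\mathcal{H}_j^\kappa$ of norm at most $C\sup|F|$. The constant $C$ is independent of $j$ and $F$.
\end{lemma}
\begin{proof}
By Proposition \ref{ring}(iii), finitely many homogeneous elements of $R_C$ have $o$ as their only common zero. Lift them to $\mathcal{H}^1_j$, and subtract constants so that the lifts vanish at $y$. Let $s_i\in H^0(L^{k_j})$ be the corresponding sections and $\Sigma=\sum|s_i|^2$. Then $\Sigma\leq C$ on $N$, and $\Sigma\geq C^{-1}$ on $B_j(\ve)\backslash B_j(\ve/2)$.

Let $\chi$ be a cutoff for this annulus. Solve $\db u=F\sigma_j^\kappa\db\chi$ with the weight $\Sigma^{-c}$, which is allowed when $\kappa\geq c+1$. Near $y$ the section $u$ is holomorphic, and its pullback to $M$ lies in the multiplier ideal of $\fm^c$. Hence $w(u)\geq c\,w(\fm)-n>a$ if $c$ is large. Now take $\chi F-u/\sigma_j^\kappa$.
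\end{proof}

\begin{proposition}\label{jets}
We have $h_C=h_v$. Let $P^i_j$ be holomorphic functions converging to a homogeneous basis $P^i$ of $R_C^{\leq a}$. For large $j$ they form a basis of $R/\fa_{>a}$. If holomorphic functions $F_j$ converge to $F$ uniformly near $o$, then the coordinates of $F_j$ in this basis converge to the coefficients of the $P^i$ in the expansion of $F$.
\end{proposition}
\begin{proof}
Let $J=(R/\fa_{>a})^*$, with the norm $|\cdot|_j$ dual to that of $\mathcal{H}_j^{\kappa_0}$. By Lemma \ref{extend},
$$|\ell(F)|\leq C_\ve|\ell|_j\sup_{B_j(\ve)}|F|\qquad\text{for }\ell\in J.$$
So a sequence $\ell_j\in J$ with $|\ell_j|_j=1$ has a limit $\ell(F)=\lim\ell_j(F_j)$. This limit is defined on all $F$ as in the statement, and is continuous for uniform convergence near $o$.

For $\kappa\geq\kappa_0$, let $S_j\in\mathcal{H}_j^\kappa$ represent $\ell_j$. These functions are bounded in norm, and subconverge to some $S$. By Proposition \ref{ring}, $S$ represents $\ell$ for $\|\cdot\|_\kappa$, and
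$$\|S_j\|^2=\ell_j(S_j)\to\ell(S)=\|S\|^2_\kappa.$$
Taking $\kappa=\kappa_0$ shows that $\ell\neq0$. Now apply Lemma \ref{convex}(ii) and Proposition \ref{lower} to the sequence $\kappa k_j$. We get
$$\int\kappa\rho|S|^2e^{-\kappa\rho}d\mu\leq(a+n)\|S\|_\kappa^2.$$
Let $F_i$ be a homogeneous basis of $R_C$, orthonormal for $\|\cdot\|_1$, with degrees $a_i$. Then $\|F_i\|_\kappa^2=\kappa^{-a_i-n}$, and the last inequality reads
$$\sum_i(a_i-a)|\ell(F_i)|^2\kappa^{a_i}\leq0.$$
Letting $\kappa\to\infty$ shows that $\ell$ vanishes on $R_C^{>a}$.

Thus the limits form a subspace of $(R_C^{\leq a})^*$ of dimension $h_v(a)$. In particular $h_v\leq h_C$. Let $\mathcal{F}^a\supset R_C^{>a}$ be the annihilator of this subspace in $R_C$. It consists exactly of those $F\in R_C$ that are limits near $o$ of functions $F_j\in\fa_{>a}$. Indeed, if $F\in\mathcal{F}^a$, we can subtract from its lifts a small combination of the $S_j$. Consequently $(\mathcal{F}^a)^qR_C\subset\mathcal{F}^{qa}$ for all $q\in\mathbb{N}$.

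It remains to show that $\mathcal{F}^a=R_C^{>a}$, for then the limits span $(R_C^{\leq a})^*$, and all the assertions follow. We compare volumes, as in \cite{LX}. Suppose that $F\in\mathcal{F}^a$ has lowest degree $b\leq a$. The values of $v$ on $R$ are discrete, so we may increase $a$ slightly and assume $b<a$. Since $R_C$ is a domain, $F^qR_C^{\leq q(a-b)}$ injects into $\mathcal{F}^{qa}/R_C^{>qa}$. Hence
$$h_v(qa)\leq h_C(qa)-h_C(q(a-b))\leq h_C(qa)-h_v(q(a-b)).$$
For large $q$ this contradicts Proposition \ref{ring}(iv).
\end{proof}

\subsection{Growth and finite generation}
For each value $a$ of $v$, fix a complement $E_a\subset\C[U]$ of $\fa_{>a}$ in $\fa_a$. The next lemma is a three circle argument, in the spirit of \cite{DS2}.

\begin{lemma}\label{growth}
Along every blowup sequence, a basis of $E_a$ orthonormal for $|\cdot|_{r_j}$ subconverges on every ball to an orthonormal basis of $R_C^a$. In particular $|g|_{r/2}/|g|_r\to2^{-a}$ as $r\to0$, uniformly in $g\in E_a\backslash\{0\}$.
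\end{lemma}
\begin{proof}
For a holomorphic germ $g\in\fa_a$, let $[g]_r$ be the infimum of $|g'|_r$ over all $g'$ holomorphic on $B(y,r)$ with $g'-g\in\fa_{>a}$. Suppose that $g_j\in\fa_a$, with $|g_j|_{r_j}\leq1$, converge locally to $F$. By Proposition \ref{jets}, $F$ has no components of degree less than $a$, and
$$[g_j]_{sr_j}\to|F_a|_s\qquad\text{for }0<s\leq1.$$
Indeed, the upper bound is obtained by replacing $g_j$ by a congruent combination of the $P_j^i$. The lower bound follows by passing to the limit of minimizers. Applying this to minimizers shows that $[g]_{r/2}/[g]_r\to2^{-a}$, uniformly in $g$.

Let $a'$ be the next value of $v$, and let $\eta(r)$ be the supremum of $|g|_r^2/[g]_r^2$ over $g\in E_a\backslash\{0\}$. The limit above satisfies
$$|F|^2_{1/2}\leq4^{-a}|F_a|_1^2+4^{-a'}(1-|F_a|_1^2).$$
Therefore $\eta(r/2)-1\leq4^{a-a'}(\eta(r)-1)+o(\eta(r))$, and so $\eta(r)\to1$. Thus limits of unit vectors of $E_a$ are homogeneous of degree $a$ and have norm $1$. For larger balls, use the scales $\Lambda r_j$.
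\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(b)]
Any $g$ with $v(g)=a$ lies in some choice of $E_a$. By Lemma \ref{growth} and the mean value inequality, $\sup_{B(y,r)}|g|=r^{a+o(1)}$.
\end{proof}

\begin{proposition}\label{fg}
There is $a^*$ such that $\gr_vR$, and all the rings $R_C$, are generated in degrees at most $a^*$.
\end{proposition}
\begin{proof}
There are $a_*,c>0$ with the following property. For all small $r$, the union $\mathbf{g}_r$ of $|\cdot|_r$-orthonormal bases of the $E_a$, $0<a\leq a_*$, satisfies
\begin{equation}\label{annulus}
|\mathbf{g}_r|\geq c\quad\text{on }B(y,r)\backslash B(y,r/2).
\end{equation}
Otherwise, by Lemma \ref{growth}, some tangent cone would contain a point other than $o$ at which $R_C^{>0}$ vanishes.

Apply \eqref{annulus} and Lemma \ref{growth} at all scales below $2r_j$. On $B_j(2)$ we get $|\mathbf{g}_{r_j}|\geq C^{-1}d_j^{a_*+1}$, where $d_j$ is the rescaled distance to $y$. Similarly, a unit vector $F_j\in E_a$ satisfies $|F_j|\leq Cd_j^{a-1}$. So $|F_j|\,|\mathbf{g}_{r_j}|^{-n-2}\leq C$ whenever $a>a^*=(n+2)(a_*+1)+1$.

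The manifold $\{|\sigma_j|^2>e^{-1}\}\cap N_0\subset B_j(2)$ is Stein, and $\Ric\geq0$ on it. By Skoda's division theorem \cite{De}, $F_j=\mathbf{g}_{r_j}\cdot\mathbf{h}_j$ there, with $\mathbf{h}_j$ holomorphic and bounded in $L^2$. Pass to the limit and take components of degree $a$. This shows that $R_C^a$ is spanned by products of elements of lower positive degree.

By Proposition \ref{jets} and Lemma \ref{growth}, the structure constants of $\gr_vR$ in the orthonormal bases converge to those of $R_C$. So the same holds in $\gr_vR$.
\end{proof}

Let $E=\bigoplus_{0<a\leq a^*}E_a$ and $\bG=\prod_aGL(E_a)$. Fix a basis $\mathbf{F}=(g_1,\dots,g_\nu)$ of $E$ adapted to this sum, with $a_i=v(g_i)$. It embeds $W$ in $\C^\nu$. By Gram-Schmidt we get a continuous path $\gamma_r\in\bG$ such that $\mathbf{F}_r=\gamma_r\mathbf{F}$ is $|\cdot|_r$-orthonormal in each $E_a$. By Lemma \ref{growth},
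\begin{equation}\label{slow}
\|\gamma_r^{\pm1}|_{E_a}\|=r^{\mp a+o(1)}.
\end{equation}
Along a blowup sequence, $\mathbf{F}_{r_j}$ subconverges to a map $\mathbf{F}_\infty:C\to V=\Spec R_C\subset\C^\nu$. Convergence of the structure constants means that $\gamma_{r_j}W\to V$ in the multigraded Hilbert scheme of \cite{HS}. Together with \eqref{annulus} and \eqref{slow}, this proves Theorem \ref{main2}(c), for the variety $V$ attached to any blowup sequence.

\section{The volume form of a tangent cone}\label{secthodge}
\subsection{Holomorphic charts}
\begin{lemma}\label{charts}
The map $\mathbf{F}_\infty$ is a homeomorphism onto $V$. For large $\Lambda$ and $j$, the map $\mathbf{F}_{r_j}$ embeds $B_j(\Lambda)$. Near each smooth point of $V$, the images are holomorphic graphs over $V$ that converge to $V$.
\end{lemma}
\begin{proof}
The map $\mathbf{F}_\infty$ is injective by Proposition \ref{ring}(iii), and proper by homogeneity.

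The completion $\hat R$ is a domain. Since $h_v(a)\sim\Theta a^n/n!$ and $\fa_a\supset\fm^{\lceil Ca\rceil}$, the quotient of $\hat R$ by $\bigcap_a\fa_a\hat R$ has dimension $n$. So this intersection is zero. By Chevalley's lemma, every power of $\fm$ contains some $\fa_a$. Proposition \ref{fg} now shows that $\mathbf{F}$ generates $\fm$, so it is an embedding near $y$. It also shows that $\fa_{>a}$ is generated by the monomials in $\mathbf{F}$ of weight greater than $a$.

Hence, for each $P$ of weight $a$ in the ideal of $W$, there is a convergent power series $Q$ of weighted order greater than $a$ with $(P+Q)(\mathbf{F})=0$. We choose $Q$ to depend linearly on $P$. By \eqref{slow}, the terms $Q$ disappear in the rescaled limit. So every homogeneous equation of $V$ is a locally uniform limit of holomorphic functions vanishing on the images $\mathbf{F}_{r_j}(B_j(\Lambda))$.

Near a smooth point $z\in V$, the images therefore lie in connected graphs converging to $V$. If $z\in\mathbf{F}_\infty(C)$, the images are nonempty closed analytic subsets of dimension $n$ of these graphs, and so they fill them. Thus $\mathbf{F}_\infty(C)\cap V^{\rm reg}$ is open and closed in $V^{\rm reg}$. It is nonempty, because $\mathbf{F}_\infty(C)$ is Zariski dense. As $V$ is irreducible, $\mathbf{F}_\infty$ is onto.
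\end{proof}

From now on we identify $C$ with $V$.

\subsection{The Hodge metric near the boundary}
On $N_0$, the form $\Omega$ identifies the Hodge line bundle $f_*K_{M/N}$ with $K_N^{-1}$. By \eqref{twisted}, the Hodge norm becomes a constant multiple of the $\omega$-norm. We use the following case of the b-semiampleness theorem; see \cite{Ko} for the identification of the moduli part with the canonical extension.

\begin{theorem}[\cite{BFMT}]\label{bfmt}
There are a projective resolution $\pi:\tilde N\to N$, with $\tilde D=\pi^{-1}(D)$ simple normal crossings, and $q\in\mathbb{N}$, such that the canonical extension of $(f_*K_{M/N})^q$ to $\tilde N$ is a globally generated line bundle.
\end{theorem}

Enlarging $D$ if necessary, we assume that $\pi$ is an isomorphism over $N_0$. Fix generating sections $\tau=(\tau_0,\dots,\tau_p)$, and let $\Phi=[\tau]:\tilde N\to\mathbb{P}^p$. We view the $\tau_l$ as sections of $K_N^{-q}$ on $N_0$, and put $\eta=\sum|\tau_l|^2_\omega$. Then
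\begin{equation}\label{volform}
\mu=c\,\eta^{1/q}\left(\sum|\tau_l|^2\right)^{-1/q},
\end{equation}
where the last factor is the volume form defined by $\tau$.

We stratify $\tilde N$ by the connected open strata of $\tilde D$, including $N_0$ itself. The next lemma is a version of results on the boundary behavior of the Hodge metric that go back to \cite{CKS}; see also \cite{GGLR}.

\begin{lemma}\label{hodge}
On each stratum $S$ there is a positive real-analytic function $\eta_S$ with the following properties.
\begin{itemize}
\item[(i)] Let $S=\{z_1=\dots=z_k=0\}$ in a small chart. Suppose that $x_j,x_j'\in N_0$ converge to $x,x'\in S$ in this chart, with all $\log|z_i(x_j)/z_i(x_j')|$ bounded. Then $\eta(x_j)/\eta(x'_j)\to\eta_S(x)/\eta_S(x')$.
\item[(ii)] Near $\overline S\backslash S$, the functions $\eta_S^{\pm1}$ are bounded by a power of the logarithm of the distance to $\overline S\backslash S$.
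\item[(iii)] $\eta_S$ is constant on each irreducible component of each fiber of $\Phi|_S$.
\end{itemize}
\end{lemma}
\begin{proof}
Use coordinates $(z,z')$ and put $t_i=-\log|z_i|$. After a ramified cover, the local monodromies are unipotent, with logarithms $\mathsf{N}_i$. The extended Hodge line is then generated by
$$\exp\left(\sum\frac{\log z_i}{2\pi\sqrt{-1}}\mathsf{N}_i\right)e(z,z'),$$
where $e$ is holomorphic and vector valued. If $Q$ is the polarization, the squared norm of this generator is
$$h=\sum_\alpha c_\alpha Q(\mathsf{N}^\alpha e,\overline e)\,t^\alpha.$$
We have $\eta=h^q\sum|\hat\tau_l|^2$, where the $\hat\tau_l$ are holomorphic functions without common zeros.

Consider the sector $t_1\geq\dots\geq t_k\geq t_{k+1}=1$; the other orderings are the same. Let $\mathsf{W}^i$ be the weight filtration of $\mathsf{N}_1+\dots+\mathsf{N}_i$, centered at $0$. Let $d_i$ be the least integer with $e(0,z')\in\mathsf{W}^i_{d_i}$, and put $T=\prod_i(t_i/t_{i+1})^{d_i}$. We use two facts from \cite{CK,CKS,Kas}.
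\begin{itemize}
\item The limit variations of mixed Hodge structure are admissible, so their Hodge numbers do not jump at deeper strata. Hence $d_i$ is independent of $z'$, and $e\in\mathsf{W}^i_{d_i}$ along all of $\{z_1=\dots=z_i=0\}$.
\item $h\geq C^{-1}T$. This is the norm estimate, applied to a splitting of the $\mathsf{W}^i$ compatible with the Deligne bigrading of the limit mixed Hodge structure. The top Hodge piece is a line, so it lies in a single summand.
\end{itemize}

Suppose that $\alpha_1+\dots+\alpha_i>d_i$ for some $i$, and take the least such $i$. Then $Q(\mathsf{N}^\alpha e,\overline e)$ vanishes on $\{z_1=\dots=z_i=0\}$. The corresponding term of $h$ is therefore $O(|z_i|t_i^CT)=o(T)$ as $z\to0$. Every other term has $t^\alpha\leq T$, and $t^\alpha\leq T/t_k$ if $|\alpha|<d=d_k$. So $h$ is comparable to $T$, and
$$h=(1+o(1))\,c\,Q\big(\mathsf{N}(t)^de(0,z'),\overline{e(0,z')}\big),\qquad\mathsf{N}(t)=\sum t_i\mathsf{N}_i.$$

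The endomorphism $\mathsf{N}(1,\dots,1)^{-d}\mathsf{N}(t)^d$ of $\mathrm{Gr}^{\mathsf{W}^k}_d$ does not depend on $z'$, and it preserves the Hodge filtration for every $z'$. So it acts on the top Hodge line by an eigenvalue $P(t)$ that is independent of $z'$. Hence
$$h=(1+o(1))P(t)h_S(z').$$
Here $P$ is a homogeneous polynomial comparable to $T$, and each of its monomials is $O(T)$. It follows that $P(t+O(1))/P(t)\to1$.

Define $\eta_S$ as the limit of $\eta/t^{qd}$ along $t_1=\dots=t_k=t\to\infty$, in the original coordinates. This does not depend on the coordinates, and (i) follows. Part (ii) follows from the comparison of $h$ with $T$ at points of deeper strata.

Finally, $-\log h_S$ is a limit of psh functions. On a fiber of $\Phi$, the function $\log\sum|\hat\tau_l|^2$ is pluriharmonic. So $-\log\eta_S$ is psh on each irreducible component of a fiber. By (ii) it extends to a psh function on a smooth compactification, and so it is constant.
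\end{proof}

\subsection{The limit volume form}
We now attach to each tangent cone a point of a projective variety. Contraction with differentials gives linear maps
$$\tau_l:(\Lambda^nE)^{\otimes q}\to R.$$
The contractions are indeed regular at $y$: elements of $E$ are Lipschitz and $\eta$ has logarithmic growth, so they are in $L^2$. Let $\delta$ be the minimum of $v(\tau_l(e))-\deg e$, over all $l$ and all homogeneous $e$. The leading part of $\tau$ is a nonzero tuple $\bar\tau$ of graded maps $(\Lambda^nE)^{\otimes q}\to\gr_vR$ of degree $\delta$.

The pair $p_0=(W,[\bar\tau])$ is a point of a projective bundle over the multigraded Hilbert scheme. This bundle is a closed subscheme of a product of Grassmannians, so it embeds $\bG$-equivariantly in a projective space.

Along a blowup sequence, $\gamma_{r_j}p_0$ subconverges to a point $p=(V,[\tau^\infty])$. By \eqref{slow} and Lemma \ref{growth}, the remaining terms of $\tau$ are smaller than the leading part by a positive power of $r_j$. Hence $\tau^\infty$ is a tuple of sections of $K^{-q}$ on $V^{\rm reg}$, and suitable multiples of $\tau$ converge to it in the charts of Lemma \ref{charts}.

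Call a function on a Zariski open subset of $V$ \emph{admissible for $p$} if it has the form $\eta_S\circ\Pi$. Here $\Pi:V\dashrightarrow\tilde N$ is a rational map that sends the generic point into $S$ and satisfies $\Phi\circ\Pi=[\tau^\infty]$. By Lemma \ref{hodge}(iii), the admissible functions take a bounded number of values at each point. They are real-analytic on connected dense open sets. So \emph{there are only finitely many admissible functions for $p$}.

\begin{proposition}\label{limit}
There is a dense Zariski open set $V^\circ\subset V^{\rm reg}$ on which the metric of $C$ is the smooth K\"ahler metric $\omega_C=dd^c\rho$. It has $\Ric(\omega_C)\geq0$, and
\begin{equation}\label{limvol}
\mu=c\,\eta_\infty^{1/q}\left(\sum|\tau_l^\infty|^2\right)^{-1/q}
\end{equation}
for an admissible function $\eta_\infty$.
\end{proposition}
\begin{proof}
By Lemma \ref{growth}, each nonzero element of $R$ converges after normalization to a nonzero element of $R_C$. Apply this to homogeneous coordinates of $\pi^{-1}$. We get a rational map $\Pi:V\dashrightarrow\tilde N$, which is the limit of $\pi^{-1}$ on a Zariski open set. It satisfies $\Phi\circ\Pi=[\tau^\infty]$.

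Let $S$ be the stratum containing the image of the generic point. Choose rational functions $z_i$ that define the components of $\tilde D$ through $S$, on a Zariski neighborhood of this image. Apply the same observation to the numerators and denominators of the $z_i$, and to a function vanishing on $D$. We obtain a Zariski open set $V^\circ$, mapped by $\Pi$ into $S$, such that over its compact subsets:
\begin{itemize}
\item the graphs of Lemma \ref{charts} lie in $N_0$ for large $j$;
\item the functions $\log|z_i|$ have bounded oscillation;
\item $\tau^\infty$ has no common zeros.
\end{itemize}
By \eqref{volform} and Lemma \ref{hodge}(i), multiples of the volume forms $\mu_j$ converge locally uniformly on $V^\circ$ to the right side of \eqref{limvol}, with $\eta_\infty=\eta_S\circ\Pi$. The multiples converge to a positive number, by (R1).

The gradient estimate for $\mathbf{F}_{r_j}$ gives $k_j\omega\geq C^{-1}\omega_{\rm Eucl}$. The volume bound then gives $k_j\omega\leq C\omega_{\rm Eucl}$, locally on $V^\circ$. The Schwarz lemma for period maps gives $0\leq\omega_{\rm WP}\leq C\omega_{\rm Eucl}$ in these charts, so the logarithms of the volume densities are bounded in $C^{1,\alpha}$. By the Evans-Krylov estimate \cite{Wa}, the potentials $-\log|\sigma_j|^2$ converge to $\rho$ in $C^{2,\alpha}_{\rm loc}$. The limit is smooth because \eqref{limvol} is. Minus the logarithm of its volume density is a limit of psh functions, so $\Ric(\omega_C)\geq0$.
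\end{proof}

If $0\neq P\in R_C$, then $\log|P|$ is subharmonic on $C$. So, as in section \ref{sectprel}, proper subvarieties of $V$ have zero capacity. By the Sobolev-to-Lipschitz property of RCD spaces, the distance of $C$ is then determined by $\omega_C$, and hence by the pair $(V,\rho)$. The field $\nabla\rho$ generates the dilations $z_i\mapsto e^{a_it}z_i$. The field $\xi=J\nabla\rho$ generates the rotations $z_i\mapsto e^{\sqrt{-1}a_it}z_i$, which preserve $\rho$.

\section{Uniqueness of the tangent cone}\label{sectuniq}
Fix a tangent cone, with data $(p,\rho)$ as above, and let $\bH\subset\bG$ be the stabilizer of $p$. Its identity component permutes the finitely many admissible functions, so it fixes each of them. By \eqref{limvol}, it preserves $\mu$ up to constant factors. Let $\mathcal{U}$ be the finite-dimensional space of real harmonic functions on $C$ that are homogeneous of degree $2$ and $\xi$-invariant.

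\begin{lemma}\label{linear}
Let $\rho_l\to\rho$ locally uniformly on $V$, with $\rho_l\neq\rho$. Suppose that each $(V,\rho_l)$ is the image under $\bG$ of a tangent cone at $y$, and has the same measure $\mu$. Put $u_l=\rho_l-\rho$ and $\ve_l=\sup_{\rho\leq1}|u_l|$. Then:
\begin{itemize}
\item[(i)] $\ve_l\leq C\int_K|u_l|d\mu$, for a fixed compact set $K\subset V^\circ$;
\item[(ii)] $u_l/\ve_l$ subconverges in $L^2_{\rm loc}$ to a nonzero element of $\mathcal{U}$.
\end{itemize}
\end{lemma}
\begin{proof}
The two metrics have the same volume form. By the arithmetic-geometric mean inequality, $u_l$ is subharmonic for $dd^c\rho$, and $-u_l$ is subharmonic for $dd^c\rho_l$. This holds off a proper subvariety, and hence everywhere. The mean value inequalities on the two cones, and homogeneity, give $\ve_l\leq C\int_{\rho\leq1}|u_l|d\mu$. Choosing $K$ with $\mu(\{\rho\leq1\}\backslash K)$ small proves (i).

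The functions $u_l/\ve_l$ are locally bounded and subharmonic, so they are bounded in $W^{1,2}_{\rm loc}(C)$. A limit $u$ is subharmonic, homogeneous of degree $2$ and $\xi$-invariant. It is nonzero by (i). Since $\int e^{-\rho_l}d\mu=n!\,\Theta=\int e^{-\rho}d\mu$, we have $\int ue^{-\rho}d\mu=0$. Then
$$\int e^{-\rho}\Delta u=\int\langle\nabla u,\nabla\rho\rangle e^{-\rho}d\mu=2\int ue^{-\rho}d\mu=0,$$
so $u$ is harmonic.
\end{proof}

The next result is an analog of Matsushima's theorem.

\begin{proposition}\label{reductive}
The Lie algebra of $\bH$ is the complexification of $\R\xi\oplus J\nabla\mathcal{U}$, which acts on $\C^\nu$ by skew-Hermitian matrices. In particular $\bH$ is reductive.
\end{proposition}
\begin{proof}
Let $u\in\mathcal{U}$. For the weight $e^{-\rho}$ we have $\db^*\db u=u$, and hence $\|\db u\|=\|u\|$. Apply the Bochner-Kodaira identity on $V^\circ$ to $\chi\db u$, where $\chi\to1$ are cutoff functions. Since $\Ric(\omega_C)\geq0$, $dd^c\rho=\omega_C$ and $|\nabla u|^2\leq C\rho$, we get
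$$\|\nabla^{0,1}\db u\|^2+\|\db u\|^2\leq\|\db^*\db u\|^2=\|\db u\|^2.$$
So $\nabla u$ is a real holomorphic vector field on $V^\circ$.

If $F\in R_C^a$, then $\langle\nabla u,\nabla F\rangle$ is locally bounded, homogeneous of degree $a$, and holomorphic on $V^\circ$. It is therefore harmonic on $C$. Its lifts have bounded gradient and converge in the charts over $V^\circ$, so it lies in $R_C^a$. Thus $\nabla u$ comes from the Lie algebra of $\bG$, and is tangent to $V$.

Both $\nabla u$ and $J\nabla u$ preserve $\mu$. The second also preserves $\rho$, since $\xi u=0$. So $J\nabla u$ is skew-Hermitian in our orthonormal coordinates, and $\nabla u$ is diagonalizable with real eigenvalues. Let $h_s$ be the flow of $\nabla u$. By \eqref{limvol},
$$\frac{\sum|h_s^*\tau_l^\infty|^2}{\sum|\tau_l^\infty|^2}=\frac{\eta_\infty\circ h_s}{\eta_\infty}.$$
At a general point, the right side grows at most polynomially as $s\to\pm\infty$, by Lemma \ref{hodge}(ii). Each $h_s^*\tau_l^\infty$ is a finite sum of real exponentials in $s$. Only the exponent $0$ can occur, so $h_s\in\bH$.

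Conversely, let $Y$ be in the Lie algebra of $\bH$. After subtracting a multiple of $\nabla\rho$, its flow $h_s$ preserves $\mu$. Lemma \ref{linear}(i) gives $|h_s^*\rho-\rho|\leq C|s|\rho$ for small $s$. So $Y\rho$ is locally bounded. It is harmonic on $V^\circ$, by differentiating the Monge-Amp\`ere equation, and hence $Y\rho\in\mathcal{U}$. The same applies to $JY$. Therefore, for every $Y$ in the Lie algebra,
$$Y^{1,0}\rho\in\C\rho\oplus(\mathcal{U}\otimes\C).$$
Since $\omega_C=dd^c\rho$, the field $Y^{1,0}$ is the $(1,0)$-gradient of this function.
\end{proof}

The following form of the slice argument is from \cite{DS2}. We recall the proof.

\begin{lemma}\label{luna}
Every $p'\in\overline{\bG p_0}$ sufficiently close to $p$ satisfies $p\in\overline{\bG p'}$.
\end{lemma}
\begin{proof}
Since $\bH$ is reductive, there is an affine chart centered at $p$ on which it acts linearly. In this chart choose an invariant complement $\mathcal{N}$ to the tangent space of $\bG p$. Let $\mathcal{N}'\ni p$ be the Zariski open subset where $\mathcal{N}$ is transverse to the $\bG$-orbits.

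The set $\bG p_0\cap\mathcal{N}'$ is smooth of dimension $\dim\bG p_0-\dim\bG p$. Each $\bH$-orbit in it has at least this dimension, so it consists of finitely many $\bH$-orbits. By transversality it is dense in $\overline{\bG p_0}\cap\mathcal{N}'$. So the quotient map $\mathcal{N}\to\mathcal{N}/\!/\bH$ takes finitely many values on $\overline{\bG p_0}\cap\mathcal{N}'$, and is constant there near $p$. Such points have $p$ in the closure of their $\bH$-orbit. Finally, $\bG\mathcal{N}'$ is a neighborhood of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For each $r$, consider the point $\gamma_rp_0$ together with the compact set
$$\big\{\big(\mathbf{F}_r(x),\,d(y,x)^2/2r^2\big):\ d(y,x)\leq2r\big\}\subset\C^\nu\times\R.$$
With the Hausdorff topology on compact sets, this is a continuous precompact path. Its set $\mathcal{T}$ of limit points as $r\to0$ is therefore compact and connected. The elements of $\mathcal{T}$ are the data $(p,\rho)$ of the tangent cones, where $\rho$ is recorded by its graph.

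Choose $(p,\rho)\in\mathcal{T}$ with $\dim\bG p$ maximal, and let $\mathcal{T}_0=\mathcal{T}\cap\bG\cdot(p,\rho)$. The coordinates are orthonormal on every member of $\mathcal{T}$. So $\mathcal{T}_0$ is the intersection of $\mathcal{T}$ with an orbit of the compact group $\prod_aU(E_a)$, and it is closed.

We show that $\mathcal{T}_0$ is open. Each of its points has maximal orbit dimension, so it suffices to consider a sequence $(p_l,\rho_l)\in\mathcal{T}$ converging to $(p,\rho)$. By Lemma \ref{luna} and maximality, $p_l\in\bG p$ for large $l$. Orbits are locally closed, so after acting by elements of $\bG$ tending to the identity we have $p_l=p$.

Now $\rho_l\to\rho$ locally uniformly on $V$. By continuity of the Monge-Amp\`ere operator, $\mu_l\to\mu$ weakly on $V^{\rm reg}$. There are only finitely many admissible functions, so \eqref{limvol} gives $\mu_l=c_l\mu$ for large $l$, with $c_l\to1$. After a dilation we have $\mu_l=\mu$.

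Choose $\zeta_i\in C_c^\infty(V^\circ)$ dual to a basis of $\mathcal{U}$. For $u\in\mathcal{U}$, the element $h_u=\exp(\nabla u)$ lies in $\bH$ and preserves $\mu$. Consider the maps
$$u\mapsto\left(\int(h_u^*\rho_l-\rho)\zeta_i\,d\mu\right)_i.$$
By moving $h_u$ onto $\zeta_i$, we see that they converge in $C^1$ near $u=0$. The limit vanishes at $0$, and its derivative there is invertible because $\langle\nabla u,\nabla\rho\rangle=2u$. So, after acting by elements $h_u$ tending to the identity, we may assume that
$$\int(\rho_l-\rho)\zeta_i\,d\mu=0\quad\text{for all }i.$$
If $\rho_l\neq\rho$ for infinitely many $l$, Lemma \ref{linear}(ii) gives a nonzero element of $\mathcal{U}$ orthogonal to every $\zeta_i$. This is impossible. So $(p_l,\rho_l)\in\mathcal{T}_0$ for large $l$.

Thus $\mathcal{T}_0=\mathcal{T}$, and all tangent cones at $y$ are isometric. The remaining assertions are Lemma \ref{charts} and Proposition \ref{limit}.
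\end{proof}

\section{An example}\label{sectex}
Let $M$ be an elliptic Calabi-Yau threefold given over a neighborhood of $y$ by
$$x_2^2=x_1^3+sx_1+t,$$
where $(s,t)$ are coordinates on $N$ centered at $y$. This is the situation at the cusps of the discriminant of a general Weierstrass model over $\mathbb{P}^2$.

The classical formulas for the periods show that, up to a logarithmic factor, $\mu$ has density $(|s|^3+|t|^2)^{-1/6}\leq|t|^{-1/3}$. So $\lct(\fb)$ is at least the threshold of $\fb$ for the pair $(\C^2,\frac16\{t=0\})$. Degenerating to monomial ideals as in \cite{dFEM}, we get
$$\lct(\fb)^2\mult(\fb)\geq4\cdot\tfrac56.$$
On the other hand, let $w$ be the monomial valuation with weights $(2,3,5)$ in the coordinates $(x_1,x_2,s)$ on $M$. Then $A(w)=10$. Its restriction to $R$ is monomial, with $w(s)=5$ and $w(t)=6$, so $\vol(w)=1/30$. Hence $w$ is a minimizer, and Theorem \ref{main2} gives
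$$\Theta(y)=\tfrac56,\qquad v(s)=1,\qquad v(t)=\tfrac65.$$
The limit of $s$ is a holomorphic function of degree $1$ on $C$, so it splits off a factor $\C$. The other factor is a two-dimensional cone. It has no boundary, because the singular set has zero capacity, and its angle is $2\pi\Theta(y)=5\pi/3$.

At every nearby point, $\mu$ differs from Lebesgue measure by at most a logarithmic factor, so the density is $1$ by Theorem \ref{main2}(a) and \cite{dFEM}. The cone angle at the cusp is thus created entirely by concentration of $\omega_{\rm WP}$.

\end{document}
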